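\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
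\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Localization for the doubling map]{Anderson Localization Throughout the Spectrum for Jacobi Operators Driven by the Doubling Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider half-line Jacobi operators whose coefficients are H\"older functions sampled along orbits of the doubling map. Unless the coefficients are constant, the Lyapunov exponent has finitely many zeros and, for almost every phase, the whole spectrum is pure point with exponentially decaying eigenfunctions. No smallness, fiber bunching or nondegeneracy condition is needed. The result covers the divergence-gradient model, for which localization was known near the bottom of the spectrum, as well as Schr\"odinger operators at every coupling. For the divergence-gradient model we also show that the Lyapunov exponent can vanish at a positive energy, and that as $E\to0^+$ it is always asymptotic to $cE^k$ with $c>0$ and $k$ a positive integer. We determine the exact large-deviation rate in this limit and the optimal H\"older exponent of the integrated density of states at the edge.
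\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

Let $\T=\R/\Z$, let $0<\alpha\le1$, and let $a,b\in C^\alpha(\T,\R)$ with $a>0$. This paper concerns the operators on $\ell^2(\Z_{\ge0})$ given by
\begin{equation}\label{eqn:H}
 (H(x)u)_n=-a_{n+1}u_{n+1}+b_nu_n-a_nu_{n-1},\qquad a_n=a(2^nx),\quad b_n=b(2^nx),
\end{equation}
with $u_{-1}=0$. We assume throughout that \emph{$a$ and $b$ are not both constant}. The choice $b(x)=a(x)+a(2x)$ is the divergence-gradient (\emph{div-grad}) model of Li, Wang and Zhang \cite{LWZ}. The choice $a\equiv1$ gives Schr\"odinger operators. We write $\P$ and $\E$ for Lebesgue measure and integration in $x\in\T$.

If $u$ solves $H(x)u=Eu$, then $U_n=(a_nu_n,u_{n-1})^T$ satisfies $U_n=T_n^E(x)U_0$, where
\[
 T_n^E(x)=A^E(2^{n-1}x)\cdots A^E(x),\qquad
 A^E(x)=\frac1{a(x)}\begin{pmatrix}b(x)-E&-a(x)^2\\1&0\end{pmatrix}.
\]
Let $L(E)=\lim_n\frac1n\E\log\|T^E_n\|$ be the Lyapunov exponent and put $\cZ=\{E\in\R:L(E)=0\}$. Let $\cN$ be the integrated density of states (IDS), and let $E_-$ and $E_+$ be the smallest and largest points of the support of $d\cN$. In the div-grad case $E_-=0$.

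For Schr\"odinger operators, small coupling was treated by Chulaevsky--Spencer \cite{CS} and Bourgain--Schlag \cite{BS}, away from the center and the edges of the band. Damanik--Killip \cite{DK} showed that $L>0$ almost everywhere. Avila--Damanik--Zhang proved that $\cZ$ is discrete for H\"older potentials \cite{ADZ1}. For potentials that are small or locally constant, they obtained finiteness of $\cZ$, large deviations and full localization \cite{ADZ1,ADZ2}. Their smallness assumption ensures fiber bunching, which also underlies the large-deviation estimates of \cite{DKP}. At large coupling, localization for monotone potentials with a jump is the subject of \cite{PWP}, which builds on \cite{Zh}.

The div-grad model was studied in \cite{LWZ} for $a\in C^1$ and $E\to0^+$. Put
\[
 \cV(f)=\operatorname{Var}(f)+2\sum_{j\ge1}\operatorname{Cov}\big(f,f(2^j\,\cdot)\big),\qquad
 \kappa=\big(\E[1/a]\big)^{-1},\qquad c_a=\frac\kappa8\,\cV(1/a).
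\]
It is shown there that $L(E)=c_aE+\cO(E^{3/2}|\log E|^2)$ and $\cN(E)=\sqrt E/(\pi\sqrt\kappa)+\cO(E|\log E|)$. When $c_a>0$, the authors also prove a large-deviation estimate with rate $cE/|\log E|^3$, local H\"older continuity with exponent $c\sqrt E/|\log E|^3$, and localization on a small interval $[0,E_0]$. They leave four questions open:
\begin{enumerate}
\item Does localization hold throughout the spectrum?
\item Is $L(E)>0$ for every $E\ne0$?
\item Is there a positive lower bound for $L$ near $0$ when $c_a=0$?
\item Can the H\"older exponent be kept away from zero as $E\to0^+$?
\end{enumerate}
We answer all four. Our main result settles the first one for every operator of the form \eqref{eqn:H}.

\begin{theorem}\label{thm:AL}
For a.e.\ $x$, the operator $H(x)$ has pure point spectrum, and every eigenfunction $u$, with eigenvalue $E$, satisfies
\[
 \lim_{n\to\infty}\frac1n\log\big(|u_n|+|u_{n+1}|\big)=-L(E)<0 .
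\]
Moreover, for each compact interval $I\subset(E_-,E_+)\setminus\cZ$ there are $c,C>0$ such that
\begin{equation}\label{eqn:dyn}
 \E\sup_{t\in\R}\big|\langle\delta_n,e^{-itH(x)}\chi_I(H(x))\delta_m\rangle\big|\le Ce^{-c|n-m|},\qquad m,n\ge0 .
\end{equation}
\end{theorem}

The proof rests on the following global description of the transfer matrices.

\begin{theorem}\label{thm:global}
\begin{enumerate}
\item[(i)] The set $\cZ$ is finite.
\item[(ii)] $L$ is continuous on $(E_-,E_+)$. For every compact $I\subset(E_-,E_+)$ and $\eps>0$ there are $c,C>0$ such that
\[
 \P\Big(\Big|\frac1n\log\|T_n^E(x)\|-L(E)\Big|>\eps\Big)\le Ce^{-cn},\qquad E\in I,\ n\ge1 .
\]
\item[(iii)] $L$ and $\cN$ are locally H\"older continuous on $(E_-,E_+)\setminus\cZ$.
\end{enumerate}
\end{theorem}

The answer to the second question is negative in general, and positive for a natural class.

\begin{theorem}\label{thm:zeros}
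\begin{enumerate}
\item[(i)] There is a real-analytic $a>0$ with $c_a>0$ whose div-grad model has $L(E)=0$ at some $E\in(0,E_+)$.
\item[(ii)] In the div-grad case, $\cZ=\{0\}$ whenever $1/a$ is a trigonometric polynomial. In the Schr\"odinger case, $\cZ=\emptyset$ whenever $b$ is a trigonometric polynomial.
\end{enumerate}
\end{theorem}

The last two theorems describe the bottom of the div-grad spectrum. They hold for every nonconstant H\"older $a>0$, including those with $c_a=0$.

\begin{theorem}\label{thm:asym}
In the div-grad case there are complete asymptotic expansions
\[
 L(E)\sim\sum_{j\ge1}\ell_jE^j,\qquad \cN(E)\sim\sqrt E\,\sum_{j\ge0}\nu_jE^j\qquad(E\to0^+),
\]
with $\ell_1=c_a$ and $\nu_0=1/(\pi\sqrt\kappa)$. The $\ell_j$ do not all vanish. Thus, for some integer $k\ge1$,
\begin{equation}\label{eqn:Lk}
 L(E)=\ell_kE^k+\cO(E^{k+1}),\qquad \ell_k>0 .
\end{equation}
If $c_a=0$, then $1/a(x)=1/\kappa+f(2x)-f(x)$ with $f\in C^\alpha(\T)$, and $\ell_2=\cV(f)/2$.
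\end{theorem}

\begin{remark}
The degenerate example in \cite{LWZ} is $1/a=2-\cos2\pi x+\cos4\pi x$, for which $f=\cos2\pi x$. For it we obtain $L(E)=E^2/4+\cO(E^3)$, and $L(E)>0$ for all $E\neq0$.
\end{remark}

\begin{theorem}\label{thm:sharp}
In the div-grad case the following hold.
\begin{enumerate}
\item[(i)] Fix $\eps>0$. As $E\to0^+$ and $nL(E)/|\log E|\to\infty$,
\[
 \P\Big(\Big|\frac1n\log\|T_n^E(x)\|-L(E)\Big|>\eps L(E)\Big)=\exp\Big(-\Big(\frac{\eps^2}2+o(1)\Big)nL(E)\Big).
\]
\item[(ii)] For each $\tau\in(0,1)$ there is $E_0>0$ with $L\in C^\tau([0,E_0])$ and $\cN\in C^{1/2}([0,E_0])$.
\end{enumerate}
\end{theorem}

\begin{remark}
The exponent $1/2$ is optimal by Theorem~\ref{thm:asym}. We do not treat discontinuous sampling functions, we make no claim about continuity of $L$ at $E_+$, and we do not determine which $k\ge3$ occur in \eqref{eqn:Lk}.
\end{remark}

Our approach is to run the doubling map backwards, which turns the projective cocycle into a Markov chain. By the argument of Furstenberg--Kifer \cite{FK}, large deviations for this chain can fail only if the unstable direction does not depend on the past. A Pesin graph transform shows that such a direction is continuous, and the degree argument of Damanik--Fillman \cite{DF} excludes this inside the spectrum. The idea of replacing bunching by Pesin theory is due to Viana--Yang \cite{VY}, who used it to prove continuity of the exponent for $C^{1+\eps}$ cocycles without invariant sections. We give a direct argument for H\"older cocycles. Our analysis of $\cZ$ follows \cite{ADZ1} in combining the invariance principle with analyticity in the energy and inverse spectral theory. At small energies we use a formal version of Gordin's martingale decomposition \cite{Go}. The resulting relation between exponent and variance is known as single parameter scaling; see \cite{SSS} for independent matrices.

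The sections are arranged as follows.
\begin{itemize}
\item Section~\ref{sec:chain} sets up the backward chain and studies invariant line fields.
\item Section~\ref{sec:ldt} proves Theorem~\ref{thm:global}(ii).
\item Section~\ref{sec:zeros} proves Theorem~\ref{thm:global}(i) and Theorem~\ref{thm:zeros}.
\item Section~\ref{sec:small} proves Theorem~\ref{thm:asym} and Theorem~\ref{thm:sharp}(i).
\item Section~\ref{sec:app} derives H\"older regularity and localization.
\end{itemize}
The letters $c,C$ denote positive constants whose values may vary. Functions on $\T$ are also viewed as periodic functions on $\R$.

\section{The Backward Chain and Invariant Line Fields}\label{sec:chain}

\subsection{Standard facts}
We use the following facts on ergodic Jacobi operators; see \cite[Chapters 4 and 5]{Te}. The IDS is continuous, and $L>0$ outside $[E_-,E_+]$ by the Thouless formula. The support of $d\cN$ is the almost sure spectrum of the whole-line operators over the natural extension of the doubling map. Since $H(x)$ is a compression of these operators,
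\begin{equation}\label{eqn:hull}
 \sigma(H(x))\subset[E_-,E_+]\quad\text{for a.e. }x .
\end{equation}
Parametrize $\RP$ by $v_\theta=(\cos\theta,\sin\theta)^T$, $\theta\in\R/\pi\Z$. Let $\widetilde A^E(x):\R\to\R$ be the lift of $A^E(x)$ that sends $\pi/2$ to $\pi$. It is continuous and periodic in $x$. By oscillation theory, for each $E$, a.e.\ $x$ and every $\theta$,
\begin{equation}\label{eqn:rot}
 \lim_{n\to\infty}\frac1n\widetilde A^E(2^{n-1}x)\circ\dots\circ\widetilde A^E(x)(\theta)=\pi\cN(E).
\end{equation}

A line is identified with a unit vector on it. For $M\in SL(2,\R)$, the projective action of $M$ has derivative $\|Mv\|^{-2}$ at $v$. We also identify $(z,1)^T$ with $z$, so that $M$ acts by M\"obius maps on $\widehat\C$ and by isometries on the hyperbolic plane $\HH$.

\subsection{The backward chain}
A \emph{cocycle} is a map $A\in C^\alpha(\T,SL(2,\R))$. We write $A_n(x)=A(2^{n-1}x)\cdots A(x)$, and $L(A)$ for its Lyapunov exponent. Let $\omega_1,\omega_2,\dots$ be independent fair bits, with probability $\bP$ and expectation $\bE$. For $x\in\R$ put
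\[
 X_0(x)=x,\qquad X_n(x)=\frac{X_{n-1}(x)+\omega_n}2,\qquad M_n(x)=A(X_1)\cdots A(X_n)=A_n(X_n).
\]
Then $|X_n(x)-X_n(x')|=2^{-n}|x-x'|$. Modulo $1$, $(X_n)$ is a Markov chain with transition operator
\[
 \cL f(x)=\frac12\sum_{2y=x}f(y).
\]
If $f\in C^\alpha(\T)$, then $\cL^nf\to\E f$ exponentially fast in $C^\alpha$. So Lebesgue measure is the only stationary measure. If $x$ is uniformly distributed, then $M_n(x)$ has the law of $A_n(x)$. The pair $(X_n,M_n^{-1}v)$ is a Markov chain on $\T\times\RP$, whose transition operator $P$ preserves continuous functions.

Suppose $L(A)>0$, and apply Oseledets' theorem over the baker's map $(x,\omega)\mapsto(X_1,(\omega_{j+1})_j)$. For a.e.\ $(x,\omega)\in[0,1)\times\{0,1\}^{\mathbb N}$ there is a line $u(x,\omega)$ such that $\frac1n\log\|M_n(x)^{-1}v\|$ tends to $-L(A)$ if $v=u(x,\omega)$, and to $L(A)$ otherwise.

\subsection{Invariant line fields}
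An \emph{invariant line field} is a map $u:\T\to\RP$ with $A(x)u(x)=u(2x)$.

\begin{lemma}\label{lem:nofield}
If $E\in(E_-,E_+)$, then $A^E$ has no continuous invariant line field.
\end{lemma}

\begin{proof}
Let $\theta:\R\to\R$ be a continuous lift of such a field. By connectedness there are integers $d,j$ with $\theta(x+1)=\theta(x)+d\pi$ and $\widetilde A^E(x)\theta(x)=\theta(2x)+j\pi$ for all $x$. Replacing $x$ by $x+1$ in the second identity gives $d=2d$. Hence $\theta$ is bounded, and \eqref{eqn:rot} gives $\cN(E)=j$. But $0<\cN(E)<1$.
\end{proof}

The next lemma takes the place of fiber bunching.

\begin{lemma}\label{lem:pesin}
Let $A$ be a cocycle with $L=L(A)>0$. If $u(x,\omega)=u(x)$ almost everywhere for some function $u$ of $x$ alone, then $A$ has a continuous invariant line field.
\end{lemma}

\begin{proof}
Equivariance of the Oseledets line gives $A(x)u(x)=u(2x)$ a.e. Fix $\omega$ such that $u(x,\omega)$ exists and equals $u(x)$ for a.e.\ $x$, and fix one such $x\in(0,1)$. Let $u_n$ be the line $M_n(x)^{-1}u(x)$ and put
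\[
 \Lambda_n=\|M_n(x)^{-1}u(x)\|^2=e^{-2nL+o(n)} .
\]
The map $A(X_n(x))$ sends $u_n$ to $u_{n-1}$, with derivative $\Lambda_n/\Lambda_{n-1}$ at that point. Let $\beta=2L+\alpha/2$, and let $J_n$ be the closed arc centered at $u_n$ of radius
\[
 r_n=r_0e^{-\beta n}/\Lambda_n=r_0e^{-\alpha n/2+o(n)} .
\]
Since $\log2>1/2$, we have $c\,r_02^{-\alpha n}\le r_n\le Cr_0$.

Let $|x'-x|\le\delta$. If $r_0$ and $\delta$ are small, then for every $n$ the derivative of $A(X_n(x'))$ on $J_n$ is at most $e^L\Lambda_n/\Lambda_{n-1}$. Therefore $A(X_n(x'))J_n$ lies within distance
\[
 e^{L-\beta}r_{n-1}+C(2^{-n}\delta)^\alpha
\]
of $u_{n-1}$. After decreasing $\delta$, this is at most $r_{n-1}$ for all $n$. So the arcs $M_n(x')J_n$ are nested, and
\begin{equation}\label{eqn:der}
 \text{the derivative of $M_n(x')$ on $J_n$ is at most }e^{nL}\Lambda_n=e^{-nL+o(n)} .
\end{equation}
The arcs shrink to a point $w(x')$, which is the uniform limit of $M_n(x')u_n$ and hence is continuous in $x'$. Since $M_n(x')^{-1}w(x')\in J_n$, \eqref{eqn:der} says that $\|M_n(x')^{-1}w(x')\|^2\le e^{nL}\Lambda_n\to0$. Thus $w(x')=u(x',\omega)=u(x')$ for a.e.\ $x'$ near $x$.

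We have shown that $u$ has a continuous version on an open interval $J$. By the identity $u(y)=A_m(y/2^m)u(y/2^m)$, it has one on $2^mJ$ for every $m$, and so on $\T$.
\end{proof}

\section{Large Deviation Estimates}\label{sec:ldt}

\begin{proposition}\label{prop:ldt}
Let $A$ be a cocycle such that either $L(A)=0$ or $A$ has no continuous invariant line field. Given $\eps>0$, there are $c,C>0$ such that every cocycle $A'$ sufficiently $C^0$-close to $A$ satisfies
\begin{equation}\label{eqn:ldt}
 \bP\Big(\Big|\frac1n\log\|M'_n(x)^{-1}v\|-L(A)\Big|>\eps\Big)\le Ce^{-cn}
\end{equation}
for all $x$, $v$ and $n$. The same bound holds with $\|M_n'(x)\|$ in place of $\|M_n'(x)^{-1}v\|$.
\end{proposition}

\begin{proof}
Put $L=L(A)$ and $g(x,v)=\bE\log\|M_1(x)^{-1}v\|$. We claim that $\int g\,d\nu=L$ for every $P$-stationary probability measure $\nu$. We may take $\nu$ ergodic. Its marginal on $\T$ is Lebesgue measure, and by Birkhoff's theorem
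\[
 \frac1n\log\|M_n(x)^{-1}v\|\to\int g\,d\nu\qquad\text{for $\nu\times\bP$-a.e. }(x,v,\omega).
\]
If $L=0$, the limit is $0$. If $L>0$ and the limit is not $L$, then $v=u(x,\omega)$ for $\nu\times\bP$-a.e.\ $(x,v,\omega)$. Given $x$, the variables $v$ and $\omega$ are independent, so $u(x,\omega)$ is a.e.\ a function of $x$ alone. Lemma~\ref{lem:pesin} then contradicts the hypothesis. This proves the claim.

Every weak limit point of the measures $\frac1n\sum_{j<n}(P^*)^j\delta_{(x_n,v_n)}$ is stationary. Hence
\[
 \frac1n\bE\log\|M_n(x)^{-1}v\|=\frac1n\sum_{j<n}P^jg(x,v)\longrightarrow L\qquad\text{uniformly in }(x,v).
\]
Choose $N$ such that the left side at $n=N$ is within $\eps/4$ of $L$ for all $(x,v)$. For $A'$ close to $A$, the corresponding quantity is within $\eps/2$ of $L$. By the Markov property, the increments of $j\mapsto\log\|M'_{jN}(x)^{-1}v\|$ have conditional means within $\eps N/2$ of $NL$. They are bounded by $CN$, so Azuma's inequality gives \eqref{eqn:ldt}. The last assertion follows from
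\begin{equation}\label{eqn:basis}
 \max_{i=1,2}\|M^{-1}e_i\|\le\|M\|\le\sqrt2\max_{i=1,2}\|M^{-1}e_i\|,\qquad M\in SL(2,\R).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}(ii)]
By Lemma~\ref{lem:nofield}, the proposition applies to $A^E$ for each $E\in(E_-,E_+)$. Integrating in $x$ gives a deviation bound for $T_n^{E'}$, centered at $L(E)$, for all $E'$ near $E$. In particular $|L(E')-L(E)|\le\eps$ for these $E'$. A finite cover of $I$ completes the proof.
\end{proof}

The same covering shows that \eqref{eqn:ldt}, centered at $L(E)$, holds for $A^E$ uniformly in $E\in I$.

\section{Zeros of the Lyapunov Exponent}\label{sec:zeros}

\subsection{Cocycles with zero exponent}
We use Ledrappier's invariance principle (\cite{Le}; see also \cite[Theorem 7.2]{Vi}) in the following form. If $L(A)=0$ and $(m_x)$ is a measurable family of probability measures on $\RP$ such that $dx\,dm_x$ is invariant under $(x,v)\mapsto(2x,A(x)v)$, then $A(x)_*m_x=m_{2x}$ for a.e.\ $x$.

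\begin{lemma}\label{lem:tri}
Let $A$ be a cocycle with $L(A)=0$ and $A(0)\ne\pm I$. Then one of the following holds.
\begin{enumerate}
\item[(a)] There is a continuous $z:\T\to\HH$ with $A(x)z(x)=z(2x)$.
\item[(b)] There is a continuous invariant line field $z$.
\item[(c)] $\tr A(0)=0$, and there are continuous $z_1,z_2:\T\to\RP$ with $A(x)z_1(x)=z_2(2x)$ and $A(x)z_2(x)=z_1(2x)$.
\end{enumerate}
If $A$ is entire, these maps can be chosen to extend holomorphically to maps $\C\to\widehat\C$.
\end{lemma}

\begin{proof}
We have the product formula
\begin{equation}\label{eqn:hol}
 M_n(x')M_n(x)^{-1}=(I+F_1)\cdots(I+F_n),
\end{equation}
where $F_j=M_{j-1}(x)\big[A(X_j(x'))A(X_j(x))^{-1}-I\big]M_{j-1}(x)^{-1}$. Therefore
\[
 \sum_j\|F_j\|\le C|x-x'|^\alpha\,\Xi(x),\qquad \Xi(x)=\sum_j2^{-\alpha j}\|M_{j-1}(x)\|^2 .
\]
By Proposition~\ref{prop:ldt}, outside an event of probability $Ce^{-cm}$ we have $\|M_j(x)\|\le e^{\alpha j/4}$ for all $j\ge m$, and then $\Xi(x)\le e^{Cm}$. So $\bP(\Xi(x)>t)\le Ct^{-c}$ uniformly in $x$. Take $t=|x-x'|^{-\alpha/2}$. For $|x-x'|\le1$, the matrix \eqref{eqn:hol} is then within $C|x-x'|^{\alpha/2}$ of $I$, outside an event of probability $C|x-x'|^{c}$.

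Let $m_x^{(n)}$ be the law of the line $M_n(x)e_1$. It is periodic in $x$. By the last estimate it is H\"older continuous in $x$ for the Wasserstein distance, uniformly in $n$. Also $m_x^{(n+1)}=\frac12\sum_{2y=x}A(y)_*m_y^{(n)}$. By the Arzel\`a--Ascoli theorem, the Ces\`aro means have a H\"older limit point $(m_x)$, and it satisfies $m_x=\frac12\sum_{2y=x}A(y)_*m_y$. This is the invariance required in Ledrappier's theorem. By continuity we get
\[
 A(x)_*m_x=m_{2x}\qquad\text{for all }x .
\]

Fix $\omega$ with $\|M_n(0)\|=e^{o(n)}$; almost every $\omega$ will do, by Proposition~\ref{prop:ldt}. By \eqref{eqn:hol}, $G(x)=\lim_nM_n(x)M_n(0)^{-1}$ exists locally uniformly on $\R$, and on $\C$ if $A$ is entire. Now
\[
 m_x=\big[M_n(x)M_n(0)^{-1}\big]_*M_n(0)_*m_{X_n(x)},\qquad m_0=M_n(0)_*m_{X_n(0)} .
\]
The measures $m_{X_n(x)}$ and $m_{X_n(0)}$ are exponentially close, and $M_n(0)$ acts with Lipschitz constant $e^{o(n)}$. Hence $m_x=G(x)_*m_0$ for all $x\in\R$.

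Let $K\subset SL(2,\R)$ be the stabilizer of $m_0$. It contains $A(0)\neq\pm I$. If $K$ is compact, it therefore fixes exactly one point $z_0\in\HH$. Then $z(x)=G(x)z_0$ is the unique fixed point of the stabilizer of $m_x$. So $z$ is periodic and invariant, which is (a).

If $K$ is not compact, then by Furstenberg's lemma $m_0$ is supported on one or two points. One point gives (b). For two points $p_1,p_2$, put $z_i(x)=G(x)p_i$. By connectedness, $z_i(x+2)=z_i(x)$, and there is a fixed permutation $i\mapsto i'$ with $A(x)z_i(x)=z_{i'}(2x)$. Then
\[
 A(x)z_i(x+1)=z_{i'}(2x+2)=A(x)z_i(x),
\]
so $z_i$ has period $1$. The trivial permutation gives (b). Otherwise $A(0)$ exchanges two lines and so has trace zero, which gives (c). In each case the holomorphic extension is provided by $G$.
\end{proof}

\subsection{A Jost solution at the fixed point}
For $\zeta\ne0$ put
\[
 E(\zeta)=b(0)-a(0)(\zeta+\zeta^{-1}),\qquad e(\zeta)=(a(0),\zeta)^T,\qquad Y(x,\zeta)=\zeta A^{E(\zeta)}(x).
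\]
Then $Y$ is a polynomial in $\zeta$ and $Y(0,\zeta)e(\zeta)=e(\zeta)$. For $x\in\R$ define
\[
 J_n(x,\zeta)=Y(x/2,\zeta)\cdots Y(x/2^n,\zeta)\,e(\zeta)=\zeta^nT_n^{E(\zeta)}(x/2^n)\,e(\zeta).
\]

\begin{lemma}\label{lem:jost}
The $J_n$ converge exponentially fast, locally uniformly on $\R\times\{|\zeta|<2^{\alpha/2}\}$, to a limit $J$. For some $x_*\in\R$, the holomorphic function
\[
 \Delta(\zeta)=\det\big(J(x_*+1,\zeta),J(x_*,\zeta)\big)
\]
is not identically zero.
\end{lemma}

\begin{proof}
Let $1<R<R'<2^\alpha$ and $|\zeta|^2\le R$. The eigenvalues of $Y(0,\zeta)$ are $1$ and $\zeta^2$, so $\|Y(0,\zeta)^N\|\le\frac12(R')^N$ for some $N$ independent of $\zeta$. Since $x/2^j\to0$, it follows that $\|Y(x/2,\zeta)\cdots Y(x/2^n,\zeta)\|\le C(R')^n$, locally uniformly in $x$. As $Y(x/2^{n+1},\zeta)e(\zeta)-e(\zeta)=\cO(2^{-\alpha n})$, we obtain $\|J_{n+1}-J_n\|\le C(R'2^{-\alpha})^n$. The limit satisfies $J(2x,\zeta)=Y(x,\zeta)J(x,\zeta)$.

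Since $Y(x,0)=\diag(a(0)/a(x),0)$, the vector $J(x,0)$ is a nonzero multiple of $e_1$. Let $w(x,\zeta)$ be the ratio of the second component of $J$ to the first. It is meromorphic in $\zeta$, vanishes at $\zeta=0$, and satisfies
\begin{equation}\label{eqn:ric}
 \frac1{w(2x,\zeta)}=b(x)-E(\zeta)-a(x)^2w(x,\zeta).
\end{equation}
In particular $w(x,\zeta)=\zeta/a(0)+\cO(\zeta^2)$ for every $x$.

Suppose that $w$ has period $p$ in $x$. By \eqref{eqn:ric}, $b-a^2w$ has period $p/2$. The coefficients of $\zeta^0$ and $\zeta^1$ show that $b$ and $a$ have period $p/2$, and then so does $w$. If $\Delta\equiv0$ for every $x_*$, we can start this induction at $p=1$. Then $a$ and $b$ have every period $2^{-n}$, so both are constant, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}(i)]
It suffices to consider $E\in\cZ\cap(E_-,E_+)$ with $E\ne b(0)$. Apply Lemma~\ref{lem:tri} to $A^E$. Case (b) is excluded by Lemma~\ref{lem:nofield}, and case (c) by $E\neq b(0)$. So (a) holds. Since $A^E(0)$ fixes $z(0)\in\HH$, we have $E=E(\zeta)$ and $z(0)=a(0)/\zeta$ for some $\zeta$ with $|\zeta|=1$. In the hyperbolic metric,
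\[
 \dist\big(T_n^E(x/2^n)z(0),z(x)\big)=\dist\big(z(0),z(x/2^n)\big)\to0 .
\]
Thus $J(x,\zeta)$ is a multiple of $(z(x),1)^T$ for all $x\in\R$. Since $z$ is periodic, $\Delta(\zeta)=0$. By Lemma~\ref{lem:jost}, $\Delta$ has only finitely many zeros on the unit circle.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zeros}}
Write $S_V=\left(\begin{smallmatrix}V&-1\\1&0\end{smallmatrix}\right)$. In the Schr\"odinger case $A^E=S_{b-E}$. In the div-grad case with $E\ne0$, the matrix $\left(\begin{smallmatrix}1&-a\\1&E-a\end{smallmatrix}\right)$ conjugates $A^E$ to $S_{2-E/a}$, as in \cite[Section 3.1]{LWZ}. At $E=0$ the div-grad solutions grow at most linearly, so $L(0)=0$.

\smallskip
(i) Put
\[
 r(x)=3+\sin2\pi x,\qquad s(x)=\sqrt{r(x)r(2x)-1},\qquad \frac1{a(x)}=2+\frac{s(x)+s(2x)}{r(2x)} .
\]
The function $z=(i-s)/r$ takes values in $\HH$, and $1/z(x)=-(i+s(x))/r(2x)$. Hence
\[
 z(2x)+\frac1{z(x)}=2-\frac1{a(x)} .
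\]
So $z$ is invariant under $S_{2-1/a}$. The products of this cocycle are therefore bounded, and $L(1)=0$.

Since $1/a(0)=2+4\sqrt2/3<4$, we have $1<4a(0)\le E_+$, using \cite[Theorem 1.1]{LWZ}. The average of $1/a$ on the orbit $\{1/3,2/3\}$ is $2+4\sqrt{29}/11$, which differs from $1/a(0)$. So $1/a$ is not a constant plus a coboundary, and $c_a>0$ by \eqref{eqn:gordin} below.

\smallskip
(ii) Suppose $L(S_V)=0$ for a nonconstant real trigonometric polynomial $V$. View $V$ as a Laurent polynomial in $w=e^{2\pi ix}$. Replacing $V(w^2)$ by $V(w)$ does not change the exponent, so we may assume $V(w)-V(-w)\not\equiv0$. Since $V$ is real on the unit circle, both $V(w)$ and $V(w)-V(-w)$ tend to infinity as $w\to0$ and as $w\to\infty$. Lemma~\ref{lem:tri} gives holomorphic maps $Z_1,Z_2:\C\setminus\{0\}\to\widehat\C$, equal in cases (a) and (b), with
\begin{equation}\label{eqn:Z}
 Z_j(w^2)=V(w)-1/Z_i(w),\qquad\{i,j\}=\{1,2\}.
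\end{equation}

Choose $R>1$ with $|V(w)|\ge3$ for $|w|>R$. Suppose $|Z_i|>1$ at a point with $|w|>R$. Then this holds on an arc of a circle centered at $0$. Iterating \eqref{eqn:Z}, we find arbitrarily large full circles on which $|Z_1|>1$ or $|Z_2|>1$. On such a circle, with the appropriate index $l$, \eqref{eqn:Z} gives
\[
 |V(w)-V(-w)|=|1/Z_l(w)-1/Z_l(-w)|\le2,
\]
a contradiction. So $Z_1,Z_2$ are bounded near $\infty$, and in the same way near $0$.

They are therefore rational functions. By \eqref{eqn:Z} they vanish at $0$ and $\infty$, but not identically. The zeros of $Z_i$ in $\C\setminus\{0\}$ are the poles of $Z_j(w^2)$, with multiplicity. Thus $\deg Z_1\ge2\deg Z_2+2$ and $\deg Z_2\ge2\deg Z_1+2$, which is impossible.\qed

\section{Asymptotics at the Bottom of the Spectrum}\label{sec:small}

In this section $H$ is the div-grad operator. We first recall Gordin's decomposition \cite{Go}. For $f\in C^\alpha(\T)$, let $\psi=\sum_{n\ge1}\cL^n(f-\E f)$. Then
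\begin{equation}\label{eqn:gordin}
 \hat f=f-\E f+\psi-\psi(2\,\cdot)\quad\text{satisfies}\quad \cL\hat f=0,\qquad \cV(f)=\E[\hat f^2].
\end{equation}
The quantity $\cV$ is unchanged when a constant or a H\"older coboundary is added. By \eqref{eqn:gordin}, it vanishes only on sums of such functions.

\subsection{A change of frame}
Put $\eta=\sqrt{E/\kappa}$ and $\mu=\kappa/a$, so that $\E\mu=1$. Direct multiplication gives $A^E(x)W(x)=W(2x)B_\eta(x)$, where
\[
 W(x)=\begin{pmatrix}a(x)&\kappa\eta\\1&0\end{pmatrix},\qquad
 B_\eta(x)=\begin{pmatrix}1&\eta\mu(x)\\-\eta&1-\eta^2\mu(x)\end{pmatrix}.
\]
For the rest of the section, $M_n$ refers to $B_\eta$, and $L=L(B_\eta)$. This conjugacy changes $\log\|T_n^E\|$ by $\cO(|\log E|)$. For small real $\eta$ of either sign, define $g,h=\cO(\eta)$ by
\[
 B_\eta(y)^{-1}v_\theta=e^{g(y,\theta)}v_{\theta'},\qquad\theta'=\theta+h(y,\theta).
\]
Let $\cA$ be the algebra of real trigonometric polynomials in $2\theta$ with coefficients in $C^\alpha(\T)$. We let $\cL$ act on the first variable, and write $\langle f\rangle$ for the mean over both variables. Writing $B_\eta^{-1}$ as $w\mapsto p_1w+p_2\bar w$ on $\C$, we have $g+ih=\log(p_1+p_2e^{-2i\theta})$. So $g$ and $h$ are analytic in $\eta$, with Taylor coefficients $g_j,h_j\in\cA$. The first ones are
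\begin{equation}\label{eqn:first}
 g_1=(1-\mu)\sin\theta\cos\theta,\qquad h_1=\cos^2\theta+\mu\sin^2\theta;\qquad \E g_1=0,\quad\E h_1=1 .
\end{equation}

Let $\rho(\eta)$ be the limiting average of $h$ along the backward chain. For $\eta>0$, both the inversion of the cocycle and the conjugacy $W$ reverse the sense of rotation, so \eqref{eqn:rot} gives $\rho\equiv\pi\cN(E)$ modulo $\pi$. Both sides tend to $0$ with $E$. Hence $\rho=\pi\cN(E)$ for small $\eta>0$. Since $B_{-\eta}$ is the conjugate of $B_\eta$ by $\diag(1,-1)$, $L$ is even and $\rho$ is odd in $\eta$.

\subsection{A formal martingale decomposition}
For a function $\psi(y,\theta)$ put
\[
 \nabla\psi(y,\theta)=\psi(y,\theta')-\psi(2y,\theta).
\]
Then $\cL\nabla\psi=P\psi-\psi$. By Taylor expansion in $\theta$, the operators $\nabla$ and $P$ act on formal series in $\eta$ with coefficients in $\cA$, and $P\psi=\cL\psi+\eta\cL(h_1\partial_\theta\psi)+\cdots$.

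\begin{lemma}\label{lem:poisson}
For each $f\in\cA$ there are $\psi^0,\psi^1\in\cA$, with $\psi^0$ a function of $\theta$ alone, such that
\[
 (1-P)(\eta^{-1}\psi^0+\psi^1)=f-\langle f\rangle+\cO(\eta).
\]
If $\E f(\cdot,\theta)$ does not depend on $\theta$, one can take $\psi^0=0$.
\end{lemma}

\begin{proof}
The left side equals $-(\cL h_1)\partial_\theta\psi^0+(1-\cL)\psi^1+\cO(\eta)$. Choose $\psi^0$ with $\partial_\theta\psi^0=\langle f\rangle-\E f(\cdot,\theta)$. By \eqref{eqn:first}, $F=f-\langle f\rangle+(\cL h_1)\partial_\theta\psi^0$ has mean zero in $x$ for each $\theta$. Take $\psi^1=\sum_{n\ge0}\cL^nF$.
\end{proof}

Apply the lemma order by order, starting from $\cL g$. This gives a formal series $\phi$ and a scalar formal series $\lambda$ with $(1-P)\phi=\cL g-\lambda$. By \eqref{eqn:first}, $\phi$ has no constant term. The series
\[
 D=g+\nabla\phi-\lambda=\sum_{j\ge1}\eta^jD_j\qquad\text{satisfies}\qquad\cL D_j=0\quad\text{for all }j .
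\]
Fix $N$. From now on $\phi,\lambda,D$ denote the truncations to orders below $N$, so that $g+\nabla\phi=\lambda+D+\cO(\eta^N)$ uniformly. Sum this identity along the chain $(X_n,\theta_n)$. The terms $\nabla\phi$ telescope, and the terms $D(X_{n+1},\theta_n)$ are bounded martingale differences. Hence, for every starting point, $\frac1n\log\|M_n^{-1}v\|$ is almost surely within $\cO(\eta^N)$ of $\lambda$ for large $n$. By \eqref{eqn:basis}, $L=\lambda+\cO(\eta^N)$, and so
\begin{equation}\label{eqn:main}
 g+\nabla\phi=L+D+\cO(\eta^N).
\end{equation}
The same argument with $h$ in place of $g$ expands $\rho$ to all orders, with leading term $\eta\langle h_1\rangle=\eta$. Together with the parity of $L$ and $\rho$, this proves the existence of both expansions in Theorem~\ref{thm:asym} and gives $\nu_0$.

\begin{lemma}\label{lem:sps}
$L=(1+\cO(\eta))\langle D^2\rangle+\cO(\eta^N)$.
\end{lemma}

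\begin{proof}
Since $d\theta'/d\theta=e^{-2g}$, identity \eqref{eqn:main} gives
\[
 \iint e^{-2L-2D+\cO(\eta^N)}e^{-2\phi(2y,\theta)}\,d\theta\,dy
 =\iint e^{-2\phi(y,\theta')}\,d\theta'\,dy=\iint e^{-2\phi(2y,\theta)}\,d\theta\,dy .
\]
Consider the probability measure proportional to $e^{-2\phi(2y,\theta)}\,d\theta\,dy$. Its density with respect to the uniform one is $1+\cO(\eta)$, and $D$ has mean zero for it because $\cL D=0$. As $D=\cO(\eta)$, we get $e^{2L+\cO(\eta^N)}=1+(2+\cO(\eta))\langle D^2\rangle$.
\end{proof}

\begin{lemma}\label{lem:nonflat}
The coefficients $D_j$ do not all vanish.
\end{lemma}

\begin{proof}
Suppose they do, and fix $N\ge2$ and a small $\eta>0$. By Lemma~\ref{lem:sps} and \eqref{eqn:main}, $g+\nabla\phi=\cO(\eta^N)$. Put
\[
 K_x=\{rv_\theta:\ \theta\in\R,\ 0\le r\le e^{-\phi(x,\theta)}\},\qquad Q_x=\int_{K_x}vv^T\,dv .
\]
The set $B_\eta(x)K_x$ lies between the dilates $(1\pm C\eta^N)K_{2x}$. Since $B_\eta$ preserves area, $B_\eta(x)Q_xB_\eta(x)^T$ lies between $(1\pm C\eta^N)Q_{2x}$. The matrices $Q_x$ are positive definite and $\alpha$-H\"older in $x$, both uniformly in $\eta$.

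Identify positive definite matrices modulo scalars with $\HH$, so that $Q\mapsto MQM^T$ is the M\"obius action. Let $z(x)\in\HH$ correspond to $W(x)Q_xW(x)^T$. Then $z$ is periodic, and
\[
 \dist\big(A^E(x)z(x),z(2x)\big)\le C\eta^N,\qquad\dist\big(z(x),z(x')\big)\le C\eta^{-1}|x-x'|^\alpha .
\]
Write $E=E(\zeta)=2a(0)(1-\cos t)$ with $\zeta=e^{-it}$ and $t>0$ comparable to $\eta$. The isometry $A^E(0)$ is a rotation through the angle $2t$ about $z_0=a(0)/\zeta$. It moves $z(0)$ by at most $C\eta^N$, so $\dist(z(0),z_0)\le C\eta^{N-1}$. For $n=\lceil1/\eta\rceil$ and $x\in\{x_*,x_*+1\}$, it follows that
\[
 \dist\big(T_n^E(x/2^n)z_0,z(x)\big)\le\dist\big(z_0,z(x/2^n)\big)+Cn\eta^N\le C\eta^{N-1}.
\]
The spherical metric is dominated by the hyperbolic one. So the bounded vectors $J_n(x_*,\zeta)$ and $J_n(x_*+1,\zeta)$ have determinant $\cO(\eta^{N-1})$. Since $J-J_n=\cO(e^{-c/\eta})$, we obtain $\Delta(e^{-it})=\cO(t^{N-1})$. This holds for every $N$, contradicting Lemma~\ref{lem:jost}.
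\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Let $k$ be the first index with $D_k\ne0$, and take $N=2k+1$. By Lemma~\ref{lem:sps},
\begin{equation}\label{eqn:Lk2}
 L=\eta^{2k}\langle D_k^2\rangle+\cO(\eta^{2k+1}).
\end{equation}
Since the expansion of $L$ is even in $\eta$, this gives \eqref{eqn:Lk}.

For each $\theta$, the function $D_1(\cdot,\theta)$ lies in the kernel of $\cL$ and differs from $g_1(\cdot,\theta)$ by a coboundary and a constant. Hence $\langle D_1^2\rangle=\cV(\mu)/8$ and $\ell_1=\cV(\mu)/(8\kappa)=c_a$.

If $c_a=0$, then \eqref{eqn:gordin} gives the function $f$ in the statement. With $C_\eta(x)=\left(\begin{smallmatrix}1&\eta\kappa f(x)\\0&1\end{smallmatrix}\right)$, one computes
\[
 C_\eta(2x)^{-1}B_\eta(x)C_\eta(x)=\begin{pmatrix}1&\eta\\-\eta&1-\eta^2\end{pmatrix}+\eta^2\kappa f(2x)\begin{pmatrix}1&0\\0&-1\end{pmatrix}+\cO(\eta^3).
\]
This cocycle is a polynomial in $\eta$ with $g_1=0$ and $h_1=1$, so Lemmas~\ref{lem:poisson} and~\ref{lem:sps} apply to it with the same proofs. For it, $\cL D_1=0$ forces the first coefficient of $\phi$ to be independent of $x$, so $D_1=0$. Then $D_2$ equals $-\kappa f(2x)\cos2\theta$, up to a coboundary and a function of $\theta$. Thus $\langle D_2^2\rangle=\kappa^2\cV(f)/2$ and $\ell_2=\cV(f)/2$.
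\end{proof}

\subsection{Moments and the exact deviation rate}

\begin{proposition}\label{prop:mom}
As $\eta\to0^+$, uniformly in $x$, $v$, $n$ and in $s$ from any bounded set,
\[
 \bE\|M_n(x)^{-1}v\|^s=\exp\Big(nL\Big(s+\frac{s^2}2+\cO(\eta)\Big)+\cO(\eta)\Big).
\]
\end{proposition}

\begin{proof}
Take $N=2k+1$. Let $\psi=\eta^{-1}\psi^0+\psi^1$ be given by Lemma~\ref{lem:poisson} for the function $\cL(D_k^2)$. Then $\nabla\psi=\cO(1)$, because $\psi^0$ depends only on $\theta$, and
\[
 \cL(\nabla\psi+D_k^2)=\langle D_k^2\rangle+\cO(\eta).
\]
Put $\chi=s\phi+\frac{s^2}2\eta^{2k}\psi=\cO(\eta)$. By \eqref{eqn:main},
\[
 sg+\nabla\chi=sL+sD+\frac{s^2}2\eta^{2k}\nabla\psi+\cO(\eta^{2k+1}).
\]
Exponentiate, and use $D=\eta^kD_k+\cO(\eta^{k+1})$, $\cL D=0$ and \eqref{eqn:Lk2}. This gives, uniformly in $(x,\theta)$,
\begin{align*}
 \cL\big(e^{sg+\nabla\chi}\big)&=1+sL+\frac{s^2}2\eta^{2k}\cL(\nabla\psi+D_k^2)+\cO(\eta^{2k+1})\\
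 &=\exp\Big(L\Big(s+\frac{s^2}2+\cO(\eta)\Big)\Big).
\end{align*}
Now iterate with the Markov property. The terms $\nabla\chi$ telescope to $\cO(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(i)]
Take any sequence of pairs $(E,n)$ in the stated regime, and let $x$ be uniformly distributed. By Proposition~\ref{prop:mom} and the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ}, the variables $(nL)^{-1}\log\|M_n^{-1}e_i\|$, $i=1,2$, satisfy a large-deviation principle with speed $nL$ and rate function $(t-1)^2/2$. By \eqref{eqn:basis} and the change of frame, $\log\|T_n^E\|$ has the law of $\max_i\log\|M_n^{-1}e_i\|+o(nL)$, with a uniform error. A union bound over $i$ gives the upper estimate. The upper tail for $i=1$ gives the lower estimate.
\end{proof}

\section{Applications of the Large-Deviation Estimates}\label{sec:app}

\subsection{H\"older regularity}
We use the contraction argument of Le Page \cite{LP}. In the next lemma the parameter $t$ is either $E$ in a compact interval, for the family $A^E$, or a small $\eta>0$, for the family $B_\eta$.

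\begin{lemma}\label{lem:lepage}
Let $0<\tau<1$ and $S_\tau(t)=\sum_{n\ge0}\sup_{x,v}\bE\|M^t_n(x)^{-1}v\|^{-2\tau}$. Then the values of $L$ and of $\cN$ at the parameters $t$ and $t'$ differ by at most $CS_\tau(t)|t-t'|^\tau$.
\end{lemma}

\begin{proof}
Let $d$ be the sine distance on $\RP$, so that $d(Mv,Mw)=d(v,w)/(\|Mv\|\|Mw\|)$. Run the chains $v_n,v_n'$ for $t,t'$ with the same $x$, $\omega$ and initial line. Let $v_n^{(j)}$ be obtained by using $t'$ in the first $j$ steps and $t$ afterwards. The chains $v^{(j)}$ and $v^{(j-1)}$ differ by $\cO(|t-t'|)$ at time $j$, and follow the same maps from then on. The Markov property and the Cauchy--Schwarz inequality give
\[
 \bE\,d\big(v_n^{(j)},v_n^{(j-1)}\big)^\tau\le C|t-t'|^\tau\sup_{x,v}\bE\|M^t_{n-j}(x)^{-1}v\|^{-2\tau}.
\]
Summing over $j$, we get $\bE\,d(v_n,v_n')^\tau\le CS_\tau(t)|t-t'|^\tau$ for every $n$.

Now let $x$ and the initial line be independent and uniformly distributed. By Oseledets' theorem and \eqref{eqn:rot}, each of $L$ and $\cN$ is the limit of the expected averages $\frac1n\sum_{j<n}F(t,X_{j+1},v_j)$. Here $F$ is, respectively, the increment of the logarithmic norm or a fixed multiple of the increment of the angle. In both cases $F$ is Lipschitz in $(t,v)$, and the lemma follows.
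\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}(iii)]
Let $I\subset(E_-,E_+)\setminus\cZ$ be a compact interval and $\gamma=\min_IL>0$. By \eqref{eqn:ldt}, uniformly for $E\in I$,
\[
 \bE\|M_n(x)^{-1}v\|^{-2\tau}\le e^{-\tau\gamma n}+Ce^{-cn}e^{C\tau n}.
\]
So $S_\tau$ is bounded on $I$ for small $\tau$, and Lemma~\ref{lem:lepage} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(ii)]
Fix $\max(\tau,\frac12)<\tau'<1$. At $s=-2\tau'$ we have $s+s^2/2<0$. So Proposition~\ref{prop:mom} gives $S_{\tau'}(\eta)\le C/L\le CE^{-k}$ for small $E$. Choose an integer $N\ge2$ with $\tau'-(k+1)/N\ge\max(\tau,\frac12)$. Let $0\le E'<E\le E_0$ and $\delta=E-E'$.

If $\delta\le E^N$, then Lemma~\ref{lem:lepage} bounds the increments of $L$ and $\cN$ by
\[
 CE^{-k}(\delta/\sqrt E)^{\tau'}\le C\delta^{\tau'-(k+1)/N}.
\]
If $\delta>E^N$, use the expansions of Theorem~\ref{thm:asym} with remainder $\cO(E^N)$. They give $|L(E)-L(E')|\le C\delta$ and $|\cN(E)-\cN(E')|\le C\delta^{1/2}$.
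\end{proof}

\subsection{Anderson localization}
We eliminate double resonances by freezing binary digits, following Bourgain--Schlag \cite{BS}. A two-site formulation also yields \eqref{eqn:dyn}; compare \cite{GZ} for the Anderson model.

\begin{proposition}\label{prop:two}
Let $I\subset(E_-,E_+)\setminus\cZ$ be a compact interval and $\eps>0$. There are $c,C>0$ with the following property. Let $0\le m<n$ and $d=n-m$. For all $x$ outside a set of measure $Ce^{-cd}$, every formal solution of $H(x)u=Eu$ with $E\in I$ satisfies
\[
 |u_m|\le Ce^{-cd}\,\mathsf M\quad\text{or}\quad|u_n|\le Ce^{-(L(E)-\eps)d}\,\mathsf M,\qquad\text{where }\ \mathsf M=\max_{|j-m|\le3d}|u_j| .
\]
\end{proposition}

\begin{proof}
Let $I'\subset(E_-,E_+)\setminus\cZ$ be a compact interval with $I$ in its interior, and let $\gamma=\min_{I'}L>0$. We may assume that $d$ is large and that $\eps<\min(1,\gamma)/20$. It suffices to obtain the conclusion with $C\eps$ in place of $\eps$, for a constant $C$ independent of $\eps$.

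Call $y\in\T$ \emph{$(E,\ell,\eps)$-good} if the three numbers
\[
 \frac1\ell\log\|T_\ell^E(y)\|,\qquad\frac1\ell\log\|T_\ell^E(2^\ell y)\|,\qquad\frac1{2\ell}\log\|T_{2\ell}^E(y)\|
\]
are within $\eps$ of $L(E)$. Call a site $p\ge\ell$ good if $2^{p-\ell}x$ is good. For large $\ell$ and energies in $I'$ we have three facts.
\begin{enumerate}
\item[(G1)] The points that are not $(E,\ell,\eps)$-good have measure at most $Ce^{-c\ell}$.
\item[(G2)] There is an integer $K$ such that, if $y$ is $(E,\ell,\eps)$-good and $|y-y'|,|E-E'|\le2^{-K\ell}$, then $y'$ is $(E',\ell,2\eps)$-good.
\item[(G3)] If the site $p$ is $(E,\ell,2\eps)$-good, then $\|U_p\|\le2e^{-(L(E)-6\eps)\ell}\max_\pm\|U_{p\pm\ell}\|$.
\end{enumerate}
Fact (G1) is Theorem~\ref{thm:global}(ii). Fact (G2) follows from the continuity of $L$ and the bound $\|T_j^E(y)-T_j^{E'}(y')\|\le e^{Cj}(|y-y'|^\alpha+|E-E'|)$. For (G3), let $B_1,B_2$ be the transfer matrices from $p-\ell$ to $p$ and from $p$ to $p+\ell$. For a unit vector $w$, insert $ww^T+w^\perp(w^\perp)^T$ between them and use $\|B_1^Tw^\perp\|=\|B_1^{-1}w\|$. This gives
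\[
 \|B_2B_1\|\le\|B_2w\|\,\|B_1\|+\|B_2\|\,\|B_1^{-1}w\|,
\]
and we take $w=U_p/\|U_p\|$.

\smallskip
\noindent\emph{Step 1: every energy has a good site nearby.}
Let $Y_E$ be the union of the dyadic intervals of length $2^{-K\ell}$ that contain no $(E,\ell,\eps)$-good point. Then $\P(Y_E)\le Ce^{-c\ell}$. For $q\ge0$, the events $\{2^{q+jK\ell}x\in Y_E\}$, $0\le j<R$, are independent. Let $E$ run through a $2^{-K\ell}$-net of $I$. If the constant $R$ is large, the probability that all $R$ events occur for some $E$ in the net is at most
\[
 C2^{K\ell}(Ce^{-c\ell})^R\le e^{-\ell}.
\]
Put $K_1=RK$. By (G2), outside a set of measure $e^{-\ell}$, every $E\in I$ has an $(E,\ell,2\eps)$-good site in $[q+\ell,q+K_1\ell]$.

\smallskip
\noindent\emph{Step 2: the energy is almost determined by the early digits.}
Let $\ell=\lfloor\delta d\rfloor$, with a small $\delta>0$ to be fixed in Step 3. Step 1 with $q=m$ gives a good site $p_+\in(m,m+K_1\ell]$. If $m\ge K_1\ell$, Step 1 with $q=m-K_1\ell$ gives a good site $p_-\in[m-K_1\ell,m]$. Otherwise put $p_-=0$.

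Let $H_\Lambda$ be the restriction of $H$ to $\Lambda=[p_-,p_+-1]$. The vector $(H_\Lambda(x)-E)u|_\Lambda$ involves only $u_{p_--1}$ and $u_{p_+}$. By (G3) and $u_{-1}=0$, its norm is at most $Ce^{-\gamma\ell/2}\mathsf M$. If $|u_m|\le e^{-\gamma\ell/4}\mathsf M$, we are done. Otherwise
\[
 \dist\big(E,\sigma(H_\Lambda(x))\big)\le Ce^{-\gamma\ell/4}.
\]
Let $\hat x$ be $x$ truncated after $m+K_2\ell$ binary digits. For a large constant $K_2>K_1$ we have $\|H_\Lambda(x)-H_\Lambda(\hat x)\|\le e^{-\gamma\ell}$. Hence $E$ is within $Ce^{-\gamma\ell/4}$ of the set
\[
 \mathcal S(\hat x)=I'\cap\bigcup_{\Lambda'}\sigma\big(H_{\Lambda'}(\hat x)\big),
\]
where $\Lambda'$ runs over the intervals in $\Z_{\ge0}\cap[m-K_1\ell,m+K_1\ell]$. This set has at most $C\ell^3$ elements.

\smallskip
\noindent\emph{Step 3: all distant sites are good.}
Put $r=\lfloor\gamma\ell/(4K)\rfloor$, so that $Ce^{-\gamma\ell/4}\le2^{-Kr}$. Fix $\delta$ so small that $K_2\ell+r\le\eps d$. For $p\ge m+\eps d$, the point $2^{p-r}x$ is uniformly distributed and independent of $\hat x$. By (G1), outside a set of measure $Cd\ell^3e^{-cr}$, every site in $[m+\eps d,m+2d]$ is $(E',r,\eps)$-good for every $E'\in\mathcal S(\hat x)$. By (G2), all these sites are $(E,r,2\eps)$-good.

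Starting at $n$, we can therefore apply (G3) at scale $r$ a total of $\lfloor(1-\eps)d/r\rfloor$ times. This number is bounded independently of $d$, and we obtain
\[
 \|U_n\|\le Ce^{-(L(E)-6\eps)(1-2\eps)d}\,\mathsf M .
\]
The excluded sets do not depend on $E$ or $u$, and their total measure is at most $Ce^{-cd}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AL}]
Apply Proposition~\ref{prop:two} with $m=0$ and the Borel--Cantelli lemma, for countably many $I$ and $\eps$. A nonzero solution has $u_0\ne0$, so if it is polynomially bounded, the first alternative fails for large $n$. Thus, for a.e.\ $x$, every nonzero polynomially bounded solution with $E\in(E_-,E_+)\setminus\cZ$ satisfies $\limsup\frac1n\log\|U_n\|\le-L(E)$.

By Shnol's theorem, such a solution exists for spectrally almost every $E$. In view of \eqref{eqn:hull}, the continuous part of the spectral measure is then carried by the finite set $\cZ\cup\{E_\pm\}$, so it vanishes. Hence $H(x)$ has pure point spectrum.

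For the matching lower bound, let $x$ have an equidistributed orbit. Subadditivity gives $\limsup\frac1n\log\|T_n^E(x)\|\le\frac1N\E\log\|T_N^E\|$ for all $E$ and $N$. Since $\|U_n\|\ge\|U_0\|/\|T_n^E(x)\|$, it follows that $\liminf\frac1n\log\|U_n\|\ge-L(E)$.

It remains to consider each of the finitely many $E\in\cZ\cup\{E_\pm\}$. The set of $x$ for which some line $s(x)$ has
\[
 F(x)=\sum_{n\ge0}\|T_n^E(x)s(x)\|^2<\infty
\]
is measurable and invariant. If it is null, then $E$ is almost surely not an eigenvalue. Otherwise it has full measure. The line $s(x)$ is unique because the determinant is $1$, so $F(x)=1+\|A^E(x)s(x)\|^2F(2x)$. Therefore
\[
 \|T_n^E(x)s(x)\|^2=\frac{F(x)}{F(2^nx)}\prod_{j<n}\Big(1-\frac1{F(2^jx)}\Big).
\]
Since $1<F<\infty$, Birkhoff's theorem shows that this decays exponentially for a.e.\ $x$. So $L(E)>0$, and by Oseledets' theorem $\frac1n\log\|T_n^E(x)s(x)\|\to-L(E)$. This proves the first assertion.

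Finally, let $m<n$, and let $u^E$ be the normalized eigenfunctions. The quantity under the expectation in \eqref{eqn:dyn} is at most $\sum_{E\in I}|u_m^E||u_n^E|\le1$. Take $\eps<\min_IL$ in Proposition~\ref{prop:two}. Outside a set of measure $Ce^{-cd}$, the sum is at most
\[
 Ce^{-cd}\sum_{|j-m|\le3d}\ \sum_{E\in I}|u_j^E|\big(|u_m^E|+|u_n^E|\big)\le Cde^{-cd},
\]
by the Cauchy--Schwarz inequality. Integrating in $x$ gives \eqref{eqn:dyn}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADZ1} A. Avila, D. Damanik, Z. Zhang, \emph{Schr\"odinger operators with potentials generated by hyperbolic transformations: I. Positivity of the Lyapunov exponent}, Invent. Math. 231 (2023).

\bibitem{ADZ2} A. Avila, D. Damanik, Z. Zhang, \emph{Schr\"odinger operators with potentials generated by hyperbolic transformations: II. Large deviations and Anderson localization}, arXiv:2402.00215.

\bibitem{BS} J. Bourgain, W. Schlag, \emph{Anderson localization for Schr\"odinger operators on $\Z$ with strongly mixing potentials}, Comm. Math. Phys. 215 (2000).

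\bibitem{CS} V. Chulaevsky, T. Spencer, \emph{Positive Lyapunov exponents for a class of deterministic potentials}, Comm. Math. Phys. 168 (1995).

\bibitem{DF} D. Damanik, J. Fillman, \emph{The almost sure essential spectrum of the doubling map model is connected}, Comm. Math. Phys. 400 (2023).

\bibitem{DK} D. Damanik, R. Killip, \emph{Almost everywhere positivity of the Lyapunov exponent for the doubling map}, Comm. Math. Phys. 257 (2005).

\bibitem{DZ} A. Dembo, O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.

\bibitem{DKP} P. Duarte, S. Klein, M. Poletti, \emph{H\"older continuity of the Lyapunov exponents of linear cocycles over hyperbolic maps}, arXiv:2110.10265.

\bibitem{FK} H. Furstenberg, Y. Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983).

\bibitem{GZ} L. Ge, X. Zhao, \emph{Exponential dynamical localization in expectation for the one dimensional Anderson model}, J. Spectr. Theory 10 (2020).

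\bibitem{Go} M. I. Gordin, \emph{The central limit theorem for stationary processes}, Dokl. Akad. Nauk SSSR 188 (1969).

\bibitem{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem{LP} \'E. Le Page, \emph{R\'egularit\'e du plus grand exposant caract\'eristique des produits de matrices al\'eatoires ind\'ependantes et applications}, Ann. Inst. H. Poincar\'e Probab. Statist. 25 (1989).

\bibitem{LWZ} L. Li, W. Wang, S. Zhang, \emph{One-dimensional divergence-type Jacobi operators driven by the doubling map}, arXiv:2608.22626.

\bibitem{PWP} Y. Peng, C. Wang, D. Piao, \emph{Anderson localization for Schr\"odinger operators with monotone potentials generated by the doubling map}, arXiv:2604.02839.

\bibitem{SSS} R. Schrader, H. Schulz-Baldes, A. Sedrakyan, \emph{Perturbative test of single parameter scaling for 1D random media}, arXiv:math-ph/0405019.

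\bibitem{Te} G. Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, Amer. Math. Soc., 2000.

\bibitem{Vi} M. Viana, \emph{Lectures on Lyapunov Exponents}, Cambridge University Press, 2014.

\bibitem{VY} M. Viana, J. Yang, \emph{Continuity of Lyapunov exponents in the $C^0$ topology}, Israel J. Math. 229 (2019); arXiv:1612.09361.

\bibitem{Zh} Z. Zhang, \emph{Uniform positivity of the Lyapunov exponent for monotone potentials generated by the doubling map}, Comm. Math. Phys. 405 (2024).

\end{thebibliography}

\end{document}
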